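\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\renewcommand{\phi}{\varphi}
\renewcommand{\setminus}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The integral Hodge conjecture for tropical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the tropical Hodge conjecture, with integer coefficients. The conjecture says that on a smooth projective tropical variety, a homology class of type $(p,p)$ comes from a tropical cycle if it is killed by the eigenwave. It was known for divisors and, with rational coefficients, for varieties that have a rational triangulation. A tropical chain records a framing on each cell. We use chains that also record where the cell sits, a unipotent refinement resembling the truncated group algebras in Katz's non-abelian version of Whitney's theorem. The result also holds for all tropical tori. In particular, Kontsevich's proposed test of the classical Hodge conjecture on tropical abelian varieties does not yield a counterexample in any dimension.
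\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $X$ be a compact tropical manifold of dimension $d$. A tropical chain of type $(a,b)$ is a $b$-dimensional chain whose cells are framed by integral $a$-vectors. These chains compute the tropical homology groups $H_{a,b}(X;\Z)$ of \cite{IKMZ}. A tropical $p$-cycle is a balanced $p$-dimensional polyhedral complex in $X$ with rational slopes and integer weights. If each of its cells is framed by its weight times its own primitive volume element, one obtains a class in $H_{p,p}(X;\Z)$. Mikhalkin and Zharkov \cite{MZ} showed that such classes are killed by the eigenwave
\[\phi:H_{p,p}(X;\Z)\rightarrow H_{p+1,p-1}(X;\R),\]
which is the tropical form of the monodromy operator. The tropical Hodge conjecture asserts the converse, with rational coefficients, for projective varieties and for abelian varieties \cite{Zharkov,APCS}. For tropical abelian varieties it is implied by the classical Hodge conjecture. Kontsevich therefore proposed to disprove the latter by finding a tropical Weil class that is not the class of a cycle; see \cite{Zharkov}.

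Jell, Rau, and Shaw \cite{JRS} proved the conjecture for $p=d-1$, over $\Z$. Amini and Piquerez \cite{APCS} proved it for all $p$, over $\Q$, when $X$ is projective and has a triangulation with rational vertices. For abelian varieties of small dimension, the rational statement can also be drawn from Markman's work on the classical conjecture \cite{Markman}. What remains is the case in which the edge lengths of $X$ span a $\Q$-vector space of dimension greater than one, as they do in Kontsevich's examples. One can approximate such an $X$ by rational varieties, but a cycle on an approximation has no reason to deform back to $X$.

Our construction resembles an idea of Katz \cite{Katz}. The cycle space of a graph knows which edges a closed path uses and does not determine the graph. Katz passes to the truncations $\Z[\pi_1]/J^{k+1}$ of the group algebra (over a field, in his case), where $J$ is the augmentation ideal. There each edge acquires a second-order coefficient whose boundary is the position of that edge, and these positions force the edges to fit together correctly. Tropical homology has a similar defect: a framing need not have anything to do with the cell that carries it. We repair it in a similar way, by enlarging the coefficients to a unipotent system that records positions. The positions will then force a closed chain to be homologous to one whose framings are tangent to its cells.

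Here is the enlargement; details are in Section~\ref{s:chains}. Let $\Gamma\subset\R$ be a finitely generated group containing the coordinates of the vertices of $X$, and let $F_a$ be the system of $a$-vector framings. On a single cell, the new coefficients are
\[G_p\cong F_p\oplus(\Gamma\otimes F_{p+1})\oplus(\Wedge^2\Gamma\otimes F_{p+2})\oplus\cdots,\]
with products taken over $\Z$. The isomorphism depends on a base-point. A framing $w$ placed at the position $x$ has components $w$, $x\wedge w$, and higher moments. When $X$ is a torus, $G_p$ is a module over $\Z[\pi_1(X)]/J^{k+1}$, where $k=d-p$ is the codimension. The eigenwave sees only the first two summands. We show that the classes which lift through all of them come from tropical cycles, and we deduce the following.

\begin{theorem}\label{t:main}
Let $X$ be a compact tropical manifold. Suppose that one of the following holds:
\begin{enumerate}
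\item $X$ is projective or, more generally, some line bundle on $X$ satisfies the hard Lefschetz theorem;
\item $X$ is a tropical torus $\R^d/\Lambda$, polarized or not;
\item $X$ has rational vertices.
\end{enumerate}
Then for every $p$, every $\alpha\in H_{p,p}(X;\Z)$ with $\phi(\alpha)=0$ is the class of a tropical $p$-cycle with integer weights.
\end{theorem}

As in the conjecture, the weights may have either sign. Case (3) removes both projectivity and denominators from the theorem of Amini and Piquerez. The absence of denominators is special to tropical geometry. Engel, de Gaay Fortman, and Schreieder \cite{EGFS} have shown that the integral Hodge conjecture fails for a very general principally polarized complex abelian variety of dimension at least four, and the denominators there grow exponentially with the dimension \cite{ES}. Although their method is inspired by tropical geometry, Theorem~\ref{t:main} shows that the failure is not visible on any one tropical abelian variety.

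The three hypotheses are used only to kill the obstructions in $\Wedge^i\Gamma$ for $i\geq2$. We do not know if they can be dropped. Is there a compact tropical manifold with a class that passes the first-order test and fails the second-order one?

Several other ingredients have antecedents. The system $G_p$ is the system of framings on the total space of a deformation of $X$, so our argument is a tropical form of spreading out, and its conclusion resembles the local invariant cycle theorem over a base of several dimensions \cite{BBD}. For divisors, the description of the eigenwave as a connecting homomorphism is in \cite{JRS}. The complex $S(\Phi)$ below occurs in the work of Amini and Piquerez on compactified fans \cite{APFans}, which contains a form of Lemma~\ref{l:local}, and it is a relative of the skeletal chain complex of rigidity theory \cite{TW}. In case (1) the higher obstructions are removed by Deligne's degeneration argument \cite{Deligne}.

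\section{Tropical chains with positions}\label{s:chains}

All polyhedra have rational slopes and at least one vertex. For a polyhedron $\sigma\subset\R^r$, let $N_\sigma\subset\Z^r$ be the lattice of integer vectors parallel to $\sigma$. A cone is unimodular if it is generated by part of a lattice basis.

As in \cite{MZ,APHodge}, a compact tropical manifold $X$ comes with a polyhedral structure. Its finite part $X^\circ$ is a finite complex of polyhedra. The union of the cells containing a given cell is embedded as a polyhedral complex in a chart $\R^r$, and changes of chart are affine with integral linear part. The tangent cone at each point, with its lattice, is isomorphic to the support of a $d$-dimensional Bergman fan. The recession cone of each cell $\sigma$ is unimodular. For each face $\rho$ of that cone, $X$ has a cell $\sigma/\rho$, the projection of $\sigma$ along $\rho$, which lies at infinity if $\rho\neq0$. The faces of $\sigma/\rho$ are the cells $\sigma'/\rho'$ with $\sigma'\subseteq\sigma$ and $\rho'\supseteq\rho$. We call $X$ projective if one chart $X^\circ\subset\R^r$ serves for all cells and the recession cones form a subfan of a projective fan. Then $X$ is the closure of $X^\circ$ in a tropical toric variety.

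The framings on a cell are
\[F_a(\sigma/\rho)=\sum_{\sigma'\supseteq\sigma}\Wedge^a(N_{\sigma'}/N_\rho)\subset\Wedge^a(\Z^r/N_\rho).\]
A framing on a cell induces one on each face, and $H_{a,b}(X;\Z)=H_b(X;F_a)$ is cellular homology with these coefficients. It is unchanged by subdivision. It may also be computed from barycentric chains $w[\Delta_0,\dots,\Delta_b]$, where $\Delta_0<\dots<\Delta_b$ is a flag of cells and $w\in F_a(\Delta_b)$. Choose a point $o_\Delta\in\sigma$ for each cell $\Delta=\sigma/\rho$. Up to sign, the eigenwave is
\[\phi(w[\Delta_0,\dots,\Delta_b])=\bigl((o_{\Delta_1}-o_{\Delta_0})\wedge w\bigr)[\Delta_1,\dots,\Delta_b].\]
Its effect on homology does not depend on the points, and we take them to be vertices.

A line bundle on $X$ is given by a $1$-cocycle $f(\Delta_0,\Delta_1)$ of affine functions with integer slopes. If $\Delta_1=\sigma/\rho$, this function is defined on the cells containing $\sigma$ and is constant along $\rho$. Cap product with the first Chern class is given by contraction:
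\[L(w[\Delta_0,\dots,\Delta_b])=\bigl(\iota_{df(\Delta_0,\Delta_1)}w\bigr)[\Delta_1,\dots,\Delta_b].\]
Put $H_m=\bigoplus_{a+b=m}H_{a,b}(X;\Q)$. The bundle satisfies hard Lefschetz if $L^j:H_{d+j}\rightarrow H_{d-j}$ is bijective for all $j\geq0$. When $X$ is projective, a combination of boundary divisors has a cocycle of the form $m_{\rho_0}-m_{\rho_1}$, where $m_\rho$ is an integral linear function depending only on $\rho$. We call such bundles toric.

We quote two results.
\begin{enumerate}
\item[(A)] Tropical manifolds satisfy Poincar\'e duality over $\Z$ \cite[Section 5]{JRS}. In particular, the Borel--Moore groups $H^{BM}_{a,b}(Y;\Z)$ of a Bergman fan $Y$ vanish for $b<\dim Y$.
\item[(B)] If $X$ is projective and has rational vertices, then some toric line bundle satisfies hard Lefschetz \cite{APHodge}.
\end{enumerate}
The class used in (B) is that of the corner locus of a convex piecewise affine function on $X^\circ$, which is linearly equivalent to a combination of boundary divisors. We need (B) only for projective $X$. Call a fan \emph{concentrated} if its Borel--Moore groups vanish as in (A). This depends only on its support $Y$. Since
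\[H^{BM}_{a,b}(\R\times Y)=H^{BM}_{a,b-1}(Y)\oplus H^{BM}_{a-1,b-1}(Y),\]
$Y$ is concentrated if and only if $\R\times Y$ is.

We now introduce positions. Let $\Gamma\subset\R$ be a finitely generated group, of rank $n\geq1$, that contains the coordinates of all vertices in all charts. Put $\Gamma^*=\Hom(\Gamma,\Z)$ and $B=\Hom(\Gamma,\R)$. For $t\in B$ and a vertex $v$, let $t(v)$ be the result of applying $t$ to each coordinate of $v$. Define
\begin{align*}
\widehat N_\sigma&=\{(t,x)\in\Gamma^*\oplus\Z^r\mid x-t(v)\in N_\sigma\},\\
G_p(\sigma/\rho)&=\Wedge^n\Gamma\otimes\sum_{\sigma'\supseteq\sigma}\Wedge^{n+p}(\widehat N_{\sigma'}/N_\rho)\qquad(p\in\Z),
\end{align*}
where $v$ is any vertex of $\sigma$. A change of chart $x\mapsto Ax+c$ has the coordinates of $c$ in $\Gamma$ and acts by $(t,x)\mapsto(t,Ax+t(c))$. Thus $G_p$ is a system of coefficients on $X$.

A vertex $v$ of $\sigma$ splits all the lattices $\widehat N_{\sigma'}$ at once by $t\mapsto(t,t(v))$. Because $\Wedge^n\Gamma\otimes\Wedge^{n-i}\Gamma^*=\Wedge^i\Gamma$, we get
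\begin{equation}\label{e:split}
G_p(\sigma/\rho)\cong\bigoplus_{i\geq0}\Wedge^i\Gamma\otimes F_{p+i}(\sigma/\rho).
\end{equation}
Let $v'$ be another vertex of $\sigma$. Write $v-v'=\sum_j\gamma_ju_j$, where $\gamma_1,\dots,\gamma_n$ is a basis of $\Gamma$ and $u_j\in N_\sigma$. A framing $w\in F_p$ placed at $v$ becomes, in the splitting at $v'$,
\begin{equation}\label{e:move}
w\pm\sum_j\gamma_j\otimes(u_j\wedge w)\pm\sum_{j<l}(\gamma_j\wedge\gamma_l)\otimes(u_j\wedge u_l\wedge w)\pm\cdots.
\end{equation}
In general, a change of vertex alters an element of the $i$th summand of \eqref{e:split} only by terms in later summands. So $G_p$ has a canonical filtration $G_p=G_p^0\supset G_p^1\supset\cdots$ with quotients $\Wedge^i\Gamma\otimes F_{p+i}$. The first quotient map
\[\pi:G_p\rightarrow F_p\]
is contraction with the factor $\Wedge^n\Gamma$.

Taken over all $p$, these filtrations give a spectral sequence that converges to the homology of the systems $G_p\otimes\Q$. Its first page is
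\begin{equation}\label{e:ss}
E_1=\bigoplus_{i,a,b}\Wedge^i\Gamma\otimes H_{a,b}(X;\Q),
\end{equation}
and $d_s$ sends the indices $(i,a,b)$ to $(i+s,a+s,b-1)$. To compute $d_1$ for $i=0$, lift $w[\Delta_0,\dots,\Delta_b]$ by placing $w$ at $o_{\Delta_0}$. This commutes with all face maps except the one that deletes $\Delta_0$, and \eqref{e:move} gives the discrepancy. Hence the composite
\[H_{p,p}(X;\Q)\xrightarrow{\ d_1\ }\Gamma\otimes H_{p+1,p-1}(X;\Q)\longrightarrow H_{p+1,p-1}(X;\R)\]
is $\pm\phi$. The second arrow is injective since $\Gamma\otimes\Q\subset\R$. Therefore
\begin{equation}\label{e:wave}
\phi(\alpha)=0\quad\text{implies}\quad d_1\alpha=0.
\end{equation}

Next we realize $G_p$ geometrically. Let $t_0\in B$ be the inclusion $\Gamma\subset\R$. It is injective, so it lies in no rational hyperplane of $B$. A cell $\sigma$ is cut out by finitely many inequalities $\langle m,x\rangle\leq c$ with $m$ integral and $c\in\Gamma$. Let $\sigma_t$ be cut out by $\langle m,x\rangle\leq t(c)$. For $t$ near $t_0$, the point $t(v)$ satisfies the same equalities as the vertex $v$, by linearity, and the same strict inequalities, by continuity. So $\sigma_t$ has the same normal fan as $\sigma$. Choose a pointed rational polyhedral cone $C_0\subset B$, with $t_0$ in its interior, such that this holds for all $\sigma$ and all non-zero $t\in C_0$. Then
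\[\widehat\sigma=\{(t,x)\mid t\in C_0,\ x\in\sigma_t\}\]
is a \emph{rational} cone with lattice $\widehat N_\sigma$. We glue these cones as the cells $\sigma$ are glued. Transverse to $\widehat\sigma$, the resulting complex is the same fan as $X^\circ$ transverse to $\sigma$. Call a cone \emph{horizontal} if it lies in $t=0$. The horizontal faces of $\widehat\sigma$ are the faces $\rho$ of the recession cone of $\sigma$, and we add cells $\widehat\sigma/\rho$ at infinity as before. Let $\widehat X$ be the part of this space over the interior of $C_0$. Its cells correspond to those of $X$, with dimensions raised by $n$. Once a generator of $\Wedge^n\Gamma$ is fixed, its system of $(n+p)$-vector framings is $G_p$. Thus a cellular $p$-chain on $X$ with coefficients in $G_p$ is the same as a cellular Borel--Moore chain of type $(n+p,n+p)$ on $\widehat X$.

The same device shows that a tropical torus $\R^d/\Lambda$, with slopes measured by $\Z^d$, has a polyhedral structure. Let $\Gamma$ contain the coordinates of $\Lambda$. Over a small rational cone around $t_0$, the quotient of $B\times\R^d$ by the maps $(t,x)\mapsto(t,x+t(\lambda))$ is, away from $t=0$, the cone over a compact rational polyhedron. Triangulate that polyhedron finely and slice at $t=t_0$.

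Finally, we measure how far a framing is from being tangent to its cell. Fix an integer $q$. Let $\Sigma$ be either a unimodular subdivision of the cones $\widehat\sigma$ that leaves the horizontal cones undivided, or a unimodular fan. In the second case no ray counts as horizontal. Let $\Omega$ be a set of cones of $\Sigma$ that is closed under passing to larger cones, and that in the first case contains no horizontal cone. Let $C(\Omega)$ be the cellular Borel--Moore complex of the corresponding open set:
\[C_b(\Omega)=\bigoplus F_q(\kappa/\rho),\]
summed over $\kappa\in\Omega$ and horizontal faces $\rho\subseteq\kappa$, including $\rho=0$, with $\dim\kappa-\dim\rho=b$. Write $\overline F_a(\kappa)=\sum_{\kappa'\supseteq\kappa}\Wedge^a(N_{\kappa'}/N_\kappa)$. A complement to $N_\kappa$ gives
\begin{equation}\label{e:tangent}
F_q(\kappa/\rho)\cong\bigoplus_j\Wedge^j(N_\kappa/N_\rho)\otimes\overline F_{q-j}(\kappa).
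\end{equation}
Say that a framing on $\kappa/\rho$ has \emph{level at most $\ell$} if it involves only the summands with $j\geq\dim\kappa-\ell$. This does not depend on the complement. Passing to a facet of $\kappa$ loses at most one tangent factor, and passing to infinity either keeps the tangent factors of a term or kills it. So the boundary map does not raise the level. We write $\gr_\ell C(\Omega)$ for the graded pieces of this filtration.

The chains of level $0$ lie on cells with $\rho=0$ and have degree at most $q$. In degree $q$, they frame each cone by an integer multiple of its own volume element. For a unimodular fan $\Phi$, let $S(\Phi)$ be the level $0$ part of $C(\Phi)$, so that
\[S_b(\Phi)=\bigoplus_{\dim\kappa=b}\overline F_{q-b}(\kappa).\]
We write $\Sigma^\eta$ for the star fan of a cone $\eta$, taken modulo the span of $\eta$.

\section{Proof of Theorem}

The plan is to lift $\alpha$ to $G_p$ and then to lower its level one step at a time. We begin by identifying the graded pieces.

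\begin{lemma}\label{l:graded}
For $\ell\geq1$, the complex $\gr_\ell C(\Omega)$ is the direct sum of an acyclic complex and of complexes $T_\eta$, one for each $\ell$-dimensional cone $\eta\in\Sigma$ with no horizontal ray. The complex $T_\eta$ is supported on the cones of $\Omega$ that contain $\eta$. If $\eta\in\Omega$, then $T_\eta$ is $S(\Sigma^\eta)$ with degrees raised by $\ell$.
\end{lemma}

\begin{proof}
Identify the faces of $\kappa$ with sets of its primitive ray generators, and let $e_I$ be the exterior product of a set $I$ of generators. Since $\kappa$ is unimodular, \eqref{e:tangent} shows that the part of $\gr_\ell$ on $\kappa/\rho$ is
\[\bigoplus_{\rho\subseteq\eta\subseteq\kappa,\ |\eta|=\ell}e_{\kappa\setminus\eta}\otimes\overline F_{q-|\kappa\setminus\eta|}(\kappa).\]
Consider the boundary of $e_{\kappa\setminus\eta}\otimes w$ in $\gr_\ell$, and let $u\in\kappa\setminus\rho$. On the facet obtained by deleting $u$ from $\kappa$, we get $0$ if $u\in\eta$, because the level drops. If $u\notin\eta$, we get $\pm e_{\kappa\setminus(\eta\cup u)}\otimes(u\wedge w)$. When $u$ is horizontal, there is also the facet at infinity obtained by adding $u$ to $\rho$. There we get $\pm e_{\kappa\setminus\eta}\otimes w$ if $u\in\eta$, and $0$ otherwise. In every case $\eta$ is preserved.

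The terms in which $\eta$ has a horizontal ray therefore form a direct summand. Filter it by $\dim\kappa$, so that only the facets at infinity remain. For fixed $\kappa$ and $\eta$, the face $\rho$ runs over all subsets of the non-empty set of horizontal rays of $\eta$. The resulting complex is a group tensored with the augmented cochain complex of a simplex. Hence this summand is acyclic.

In the other terms $\rho=0$. Those with a given $\eta$ form $T_\eta$. If $\eta\in\Omega$, then every $\kappa\supseteq\eta$ occurs, and the groups and boundary maps above are those of $S(\Sigma^\eta)$.
\end{proof}

\begin{lemma}\label{l:local}
Let $\Phi$ be a unimodular fan. If $\Phi$ and all its star fans are concentrated, then $H_b(S(\Phi))=0$ for $b\neq q$.
\end{lemma}

\begin{proof}
The complex vanishes in degrees above $q$, and it vanishes entirely if $q>\dim\Phi$. So let $b<q\leq\dim\Phi$, and use induction on $\dim\Phi$. By Lemma~\ref{l:graded} and the inductive hypothesis, $\gr_\ell C(\Phi)$ has homology only in degree $q+\ell$ when $\ell\geq1$. Thus $H_{b+1}(C(\Phi)/S(\Phi))=0$. It follows that $H_b(S(\Phi))$ injects into $H_b(C(\Phi))=H^{BM}_{q,b}(\Phi;\Z)$, which is zero.
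\end{proof}

The next lemma says that positions are enough to produce a cycle. It uses none of the three hypotheses of the theorem.

\begin{lemma}\label{l:straighten}
Let $X$ be a compact tropical manifold. Every class in the image of $\pi_*:H_p(X;G_p)\rightarrow H_{p,p}(X;\Z)$ is the class of a tropical $p$-cycle with integer weights.
\end{lemma}

\begin{proof}
Put $q=n+p$ and $D=n+d$. Choose rational polyhedral cones $C_0\supseteq C_1\supseteq\dots\supseteq C_D$, with $t_0$ in the interior of each, such that $C_{i+1}\setminus\{0\}$ lies in the interior of $C_i$.

We subdivide the cones $\widehat\sigma$ in the usual way \cite{KKMS}. First cut them by the preimages of the hyperplanes that bound the $C_i$. Then perform a stellar subdivision at a rational interior ray of each non-horizontal cone, in order of decreasing dimension. All cones are now simplicial. Finally, lower their multiplicities by stellar subdivisions at non-zero lattice points of their half-open fundamental parallelepipeds. None of these points is horizontal, because the horizontal cones are already unimodular. We obtain a unimodular subdivision $\Sigma$ that leaves the horizontal cones undivided.

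Let $\Omega_i$ be the set of cones of $\Sigma$ whose relative interior lies over the interior of $C_i$. It is closed under passing to larger cones, and
\begin{equation}\label{e:nested}
\text{every non-horizontal face of a cone in $\Omega_{i+1}$ belongs to $\Omega_i$.}
\end{equation}
Let $\eta\in\Omega_0$. Its relative interior lies in that of some $\widehat\sigma$. Up to factors of $\R$, the support of $\Sigma^\eta$ is then the tangent cone of $X^\circ$ along $\sigma$, so $\Sigma^\eta$ is concentrated by (A). Its star fans are of the same kind. By Lemmas~\ref{l:graded} and~\ref{l:local}, if $\eta\in\Omega_i$ has dimension $\ell\geq1$ and no horizontal ray, then the summand $T_\eta$ of $\gr_\ell C(\Omega_i)$ satisfies
\begin{equation}\label{e:vanish}
H_q(T_\eta)=H_{q-\ell}(S(\Sigma^\eta))=0.
\end{equation}

Now take a class $\beta\in H_p(X;G_p)$. Regard a cellular representative as a chain on $\widehat X$ and subdivide it. This gives a closed chain $c_0\in C_q(\Omega_0)$, and like every chain it has level at most $D$. Suppose that $c_i\in C_q(\Omega_i)$ is closed and has level at most $\ell=D-i\geq1$. Decompose its image in $\gr_\ell C(\Omega_i)$ by Lemma~\ref{l:graded}. The component in the acyclic summand is a boundary. By \eqref{e:vanish}, so are the components in $T_\eta$ for $\eta\in\Omega_i$. We remove all of these by subtracting from $c_i$ the boundary of a chain of level at most $\ell$. The remaining components have $\eta\notin\Omega_i$, and by \eqref{e:nested} they vanish on $\Omega_{i+1}$. So the restriction of $c_i$ to $\Omega_{i+1}$ is homologous to a chain $c_{i+1}$ of level at most $\ell-1$. After $D$ steps we have a closed chain of level $0$,
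\[c_D=\sum_{\kappa\in\Omega_D,\ \dim\kappa=q}m_\kappa e_\kappa[\kappa],\qquad m_\kappa\in\Z,\]
which is homologous to the restriction of $c_0$.

It remains to return to $X$. Let $\Omega_\infty\subseteq\Omega_D$ be the set of cones whose relative interior meets the fiber $t=t_0$. Since $t_0$ lies in no rational hyperplane, any cone of $\Sigma$ that meets this fiber has $t_0$ in the interior of its image. Hence $\Omega_\infty$ is closed under passing to larger cones, and each $\kappa\in\Omega_\infty$ meets the fiber transversally in a polyhedron $\kappa_0$ of dimension $\dim\kappa-n$ with rational slopes. The cells $\kappa_0/\rho$ subdivide $X$. Up to a shift by $n$, the complex $C(\Omega_\infty)$ is the cellular complex of this subdivision with coefficients in $G_p$. The restriction of $c_0$ to $\Omega_\infty$ represents $\beta$, so the restriction of $c_D$ does too. Therefore $\pi_*\beta$ is represented by
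\[\sum_{\kappa\in\Omega_\infty,\ \dim\kappa=q}m_\kappa\,\pi(e_\kappa)[\kappa_0].\]
Here $\pi(e_\kappa)$ is the contraction of the volume element of $\kappa$ with the $n$ coordinates of $t$. It is an integer multiple of the primitive volume element of $\kappa_0$. For a chain framed in this way, being closed is the balancing condition. So this chain is a tropical $p$-cycle.
\end{proof}

With Lemma~\ref{l:straighten} in hand, the theorem is a statement about lifting.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We first lift $\alpha$ to $H_p(X;G_p\otimes\Q)$. By \eqref{e:wave}, it is enough to show that $d_s=0$ for all $s\geq2$ in the spectral sequence \eqref{e:ss}. Grade each page by $m=a+b$. Then $d_s$ raises $m$ by $s-1$.

In case (3) we may take $\Gamma$ to be cyclic. Then $\Wedge^i\Gamma=0$ for $i\geq2$, and there is nothing to prove.

In case (2), $G_p$ is a filtered local system and $H_{a,b}(X;\Z)=\Wedge^a\Z^d\otimes\Wedge^b\Lambda$. The doubling map of $X$ is covered by the map of local systems induced by $(t,x)\mapsto(t,2x)$. It acts on the spectral sequence, and in degree $m$ it is multiplication by $2^m$. As it commutes with $d_s$, we have $d_s=0$ for $s\geq2$.

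In case (1), suppose to begin with that $X$ is projective. Choose $t\in\Hom(\Gamma,\Q)$ close to $t_0$. The polyhedra $\sigma_t$ again form a complex in $\R^r$. Indeed, disjoint cells are at positive distance and stay disjoint, while two cells that meet keep their tangent cones along their common face. We obtain a projective tropical manifold $X_t$ with rational vertices. It has the same poset of cells, the same framings, and the same toric cocycles as $X$. By (B), some toric line bundle satisfies hard Lefschetz on $X_t$, and so it does on $X$.

We may therefore assume that we are given a cocycle $f$ that satisfies hard Lefschetz. Take $\Gamma$ large enough to contain its constant terms. An affine function $\langle m,x\rangle+c$ with $c\in\Gamma$ gives the linear function $\langle m,x\rangle+t(c)$ on $\Gamma^*\oplus\Z^r$. Contraction with these functions lifts $L$ to a filtered chain map from coefficients $G_p$ to coefficients $G_{p-1}$. Up to signs, the induced operator commutes with every $d_s$ and is $1\otimes L$ on $E_1$. Because $d_1$ preserves $m$, the operator $L^j$ is a bijection from degree $d+j$ to degree $d-j$ on $E_2$ as well. Thus $E_2$ is spanned by the images, under powers of $L$, of primitive elements: those $y$ of some degree $d+j$, $j\geq0$, with $L^{j+1}y=0$. Suppose that $s\geq2$ and $E_s=E_2$. For such a $y$, the element $d_sy$ has degree $d+j+s-1$ and is killed by $L^{j+1}$. Since $L^{j+s-1}$ is injective in that degree, $d_sy=0$. Hence $d_s=0$, and the claim follows by induction on $s$.

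We now pass to integer coefficients. The obstruction to lifting $\alpha$ to $H_p(X;G_p)$ is its image $\delta\alpha\in H_{p-1}(X;G_p^1)$ under the connecting homomorphism. We have shown that $\delta\alpha$ vanishes in $H_{p-1}(X;G^1_p\otimes\Q)$. For $M\geq1$, let $G_{p,M}$ be the system constructed from $M^{-1}\Gamma$ in place of $\Gamma$. There are inclusions
\[G_p\subset G_{p,M}\subset G_p\otimes\Q\]
compatible with $\pi$, and in \eqref{e:split} the $i$th summand of $G_{p,M}$ is $M^{-i}$ times that of $G_p$. Only summands with $i\geq1$ occur in the kernel of $\pi$, so the directed union of the kernels $G^1_{p,M}$ is $G_p^1\otimes\Q$. Homology commutes with directed unions. Hence $\delta\alpha$ vanishes in $H_{p-1}(X;G^1_{p,M})$ for some $M$, and $\alpha$ lifts to $H_p(X;G_{p,M})$. Lemma~\ref{l:straighten}, applied with the group $M^{-1}\Gamma$, shows that $\alpha$ is the class of a tropical cycle with integer weights.
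\end{proof}

\begin{thebibliography}{99}

\bibitem{APHodge}
Omid Amini and Matthieu Piquerez.
\emph{Hodge theory for tropical varieties.}
arXiv:2007.07826.

\bibitem{APCS}
Omid Amini and Matthieu Piquerez.
\emph{Tropical Clemens--Schmid sequence and existence of tropical cycles with a given cohomology class.}
arXiv:2012.13142.

\bibitem{APFans}
Omid Amini and Matthieu Piquerez.
\emph{Homology of tropical fans.}
arXiv:2105.01504.

\bibitem{BBD}
Alexander Beilinson, Joseph Bernstein, and Pierre Deligne.
\emph{Faisceaux pervers.}
Ast\'erisque \textbf{100} (1982).

\bibitem{Deligne}
Pierre Deligne.
\emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales.}
Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{35} (1968), 107--126.

\bibitem{EGFS}
Philip Engel, Olivier de Gaay Fortman, and Stefan Schreieder.
\emph{Matroids and the integral Hodge conjecture for abelian varieties.}
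arXiv:2507.15704.

\bibitem{ES}
Philip Engel and Stefan Schreieder.
\emph{On the degree of subvarieties on abelian varieties.}
arXiv:2606.31894.

\bibitem{IKMZ}
Ilia Itenberg, Ludmil Katzarkov, Grigory Mikhalkin, and Ilia Zharkov.
\emph{Tropical homology.}
Math. Ann. \textbf{374} (2019), 963--1006.

\bibitem{JRS}
Philipp Jell, Johannes Rau, and Kris Shaw.
\emph{Lefschetz $(1,1)$-theorem in tropical geometry.}
\'Epijournal G\'eom. Alg\'ebrique \textbf{2} (2018), Art. 11.

\bibitem{Katz}
Eric Katz.
\emph{A non-Abelian analogue of Whitney's $2$-isomorphism theorem.}
arXiv:1208.1994.

\bibitem{KKMS}
George Kempf, Finn Knudsen, David Mumford, and Bernard Saint-Donat.
\emph{Toroidal embeddings I.}
Lecture Notes in Mathematics, 339. Springer-Verlag, Berlin, 1973.

\bibitem{Markman}
Eyal Markman.
\emph{Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds.}
arXiv:2502.03415.

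\bibitem{MZ}
Grigory Mikhalkin and Ilia Zharkov.
\emph{Tropical eigenwave and intermediate Jacobians.}
\emph{Homological mirror symmetry and tropical geometry}, 309--349, Springer, Cham, 2014.

\bibitem{TW}
Tiong-Seng Tay and Walter Whiteley.
\emph{A homological interpretation of skeletal rigidity.}
Adv. in Appl. Math. \textbf{25} (2000), 102--151.

\bibitem{Zharkov}
Ilia Zharkov.
\emph{Tropical abelian varieties, Weil classes and the Hodge conjecture.}
arXiv:2002.02347.

\end{thebibliography}

\end{document}
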